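\documentclass[11pt,reqno]{amsart}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathbf M}
\newcommand{\Co}{\mathbf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\er}{\mathfrak e}
\newcommand{\mm}{\mathfrak m}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title[Schoen--Wolfson cones minimizing in every genus]{All but finitely many stable Schoen--Wolfson cones are minimizing in every genus}
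\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gaia, Li and Orriols recently proved that the stable Schoen--Wolfson cones $C_{p,p+1}$ minimize area among Lagrangian disks, and left open the case of competitors of higher genus. We prove that for $p=1$, and for all sufficiently large $p$, $C_{p,p+1}\cap B_1$ minimizes mass among all Lagrangian integral currents with the same boundary. In particular it minimizes area among oriented Lagrangian surfaces of every genus, exact or not. For large $p$ it is the only minimizer. Finitely many values of $p$ remain open.
\end{abstract}
\maketitle

\section{Introduction}

A surface in $\CC^2$ is \emph{Lagrangian} if the standard symplectic form $\omega$ vanishes on it. Schoen and Wolfson \cite{SW} studied maps of a fixed surface which minimize area under this constraint. They showed that, apart from branch points, the singularities of a minimizer are isolated and modeled on the cones $C_{p,q}$ over the curves
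\[
\Gamma_{p,q}=\gamma_{p,q}(\Sp^1),\qquad
\gamma_{p,q}(e^{i\theta})=\frac1{\sqrt{p+q}}\left(\sqrt q\,e^{ip\theta},\,i\sqrt p\,e^{-iq\theta}\right),
\]
where $p,q$ are coprime. The piece $C_{p,q}\cap B_1$ has area $\pi\sqrt{pq}$. Up to symmetry, the stable nonflat cones are those with $q=p+1$.

Whether these cones minimize depends on the topology allowed. Gaia, Li and Orriols \cite{GLO} proved that each $C_{p,p+1}$ minimizes among Lagrangian disks. None of them minimizes among nonorientable surfaces, by \cite{Qiu} and \cite[Proposition~7.8]{SW}. The case in between is left open in \cite{GLO}.

\begin{question}
Does $C_{p,p+1}\cap B_1$ minimize area among oriented Lagrangian surfaces of arbitrary genus?
\end{question}

\subsection{Main result}
We work with currents, which covers all topological types at once. A \emph{Lagrangian current} is an integer rectifiable $2$-current $T$ in $\CC^2$ whose tangent planes are Lagrangian $\|T\|$-almost everywhere. We assume neither exactness nor compact support.

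\begin{thm}\label{main}
There is an integer $p_0$ with the following property. Let $p=1$ or $p\ge p_0$, and let $T$ be a Lagrangian current of finite mass with $\partial T=[\![\Gamma_{p,p+1}]\!]$. Then
\[
\M(T)\ge\pi\sqrt{p(p+1)}.
\]
If $p\ge p_0$, equality holds only for $T=[\![C_{p,p+1}\cap B_1]\!]$.
\end{thm}

For these $p$, the theorem of \cite{GLO} is the case $\Sigma=\mathbb D$ of the following consequence.

\begin{cor}\label{maps}
Let $p=1$ or $p\ge p_0$, and let $\Sigma$ be any compact oriented surface with boundary. Suppose that $u\in H^1(\Sigma,\CC^2)$ satisfies $u^*\omega=0$ a.e.\ and $u|_{\partial\Sigma}=\gamma_{p,p+1}\circ F$, where $F\in H^{1/2}(\partial\Sigma,\Sp^1)$ has total degree one. Then $\operatorname{Area}(u)\ge\pi\sqrt{p(p+1)}$.
\end{cor}

\begin{proof}
By the area formula, $T(\Phi)=\int_\Sigma u^*\Phi$ is a Lagrangian current with $\M(T)\le\operatorname{Area}(u)$. Smooth maps are dense in $H^{1/2}(\Sp^1,\Sp^1)$, and the degree is continuous there \cite{BM}. Hence $u$ is an $H^1$-limit of smooth maps with boundary values $\gamma_{p,p+1}\circ F_k$, where $F_k$ has total degree one. Stokes' theorem gives $\partial T=[\![\Gamma_{p,p+1}]\!]$.
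\end{proof}

\begin{remark}
I expect Theorem~\ref{main} to hold for every $p$, but I have not proved this. The values $2\le p<p_0$ remain open, and $p_0$ has not been computed. The argument for $p=1$ uses that a coordinate projection of the cone has degree one. The argument for large $p$ uses a form whose comass exceeds one only in a region that shrinks as $p$ grows.
\end{remark}

\subsection{Previous work}
The closest result is \cite{GLO}. Its proof combines a conformal parametrization, a functional from \cite{GOR} weighted by Green's functions, and Fourier analysis on the disk. Uniqueness is obtained there for $p=1$, and for $p>1$ under a regularity assumption on the boundary map. We do not use these results.

Multiple covers of the cones are unstable \cite[Section~7]{SW}. As observed in \cite{GLO}, this rules out a proof by calibration. It also means that Theorem~\ref{main} gives conical currents which minimize in the Lagrangian class while their multiples do not.

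Orriols \cite{Orr} developed existence and partial regularity for mass-minimizing Legendrian currents in the Heisenberg group. These project to Lagrangian currents of no larger mass, so the Legendrian lifts of our cones are minimizing in his sense as well. Non-exact Lagrangian minimizers have no lower density bound (see \cite{Min} and the introduction of \cite{Orr}), and we use no regularity theory.

\subsection{Structure of the proof}
We localize the difference between the mass and the integral of an exact form to a region of radius $r$ and center $a$. This gives a boundary-adjusted energy $W(r,a)$, in the spirit of Weiss \cite{Weiss}. We show that $W$ does not increase as $r$ decreases, provided that the center moves suitably. The moving center removes the neutral modes produced by translations, as the balancing condition does in \cite{GLO}.

For $p=1$ (Section~\ref{s:one}) the regions are cylinders over disks, and the monotonicity reduces to an isoperimetric inequality for one closed curve. For large $p$, Section~\ref{s:cal} constructs a homogeneous form, modeled on the calibrations of Lawlor \cite{Law}, which fails to calibrate only within distance $p^{-10}$ of the torus containing the link. Section~\ref{s:red} reduces the theorem to an estimate on one annulus, which is proved in Section~\ref{s:ann}. There we push the current forward to $BV$ functions on a cylinder, a classical device in regularity theory (see e.g.\ \cite{SS}). Multiplicity one enters through the fact that most fibers contain a single point.

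\subsection{Notation}
Put $q=p+1$ and $\Lambda=\sqrt{pq}$. For $u=(u_1,u_2)$ we use the coordinates $z=u_1$ and $w=i\bar u_2$. Then $\omega=\omega_z-\omega_w$, where $\omega_z,\omega_w$ are the area forms of the two planes. The cone is the current $\Co$ parametrized by
\[
(z,w)=\frac R{\sqrt{p+q}}\left(\sqrt q\,e^{ip\theta},\sqrt p\,e^{iq\theta}\right).
\]
Given $T$ as in Theorem~\ref{main}, let $Z=T+\Co\llcorner(\CC^2\setminus B_1)$. This is a Lagrangian cycle, and $Z-\Co$ has finite mass. Note that a Lagrangian current gives no mass to a complex line.

Let $\phi$ be a $1$-form, locally Lipschitz on $\CC^2\setminus\{0\}$ and smooth off a complex line. Suppose that $|\phi|\le C|u|(1+|\log|u||)$ and that $d\phi$ is bounded on unit Lagrangian planes. Then
\begin{equation}\label{stokes}
(Z-\Co)(d\phi)=0 .
\end{equation}
Indeed, multiply $\phi$ by a cutoff function of $M^{-1}\log|u|$. The error is a bounded form supported in $\{M\le|\log|u||\le2M\}$, and the mass of this set tends to zero as $M\to\infty$.

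Suppose also that $d\phi=1$ on the tangent planes of $\Co$. If $0\le\chi_r\le1$ are $\|\Co\|$-integrable and tend to $1$ pointwise, then \eqref{stokes} and the triangle inequality for $\|Z\|$ give
\begin{equation}\label{start}
\limsup_{r\to\infty}\int\chi_r\,\big(1-d\phi(\vec Z)\big)\,d\|Z\|\le\M(T)-\pi\Lambda .
\end{equation}

\section{Moving circles and the cone \texorpdfstring{$C_{1,2}$}{C1,2}}\label{s:one}

In this section $p=1$, and the notation introduced is local to it. We start with the inequality for curves.

Fix $r>0$ and let $L_0=2\sqrt2\pi r$. Consider a closed plane curve $w(l)$, $l\in\R/L\Z$, parametrized by arclength and enclosing signed area $\pi r^2$. Let $\vartheta(l)$ be an absolutely continuous angle of degree one. Define $b,\tau,k,g$ by
\[
w'=ie^{i(2\vartheta+b)},\qquad \tau=\sqrt2\,r\vartheta',\qquad k=1-\cos b,\qquad
g=\tfrac14(\tau-1)^2+\tfrac18\tau^2k+\tfrac3{32}k^2,
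\]
and set
\[
\ell=\int\cos b\,dl,\qquad V=\frac1{L_0}\int e^{i\vartheta}(3\cos b+2i\sin b)\,dl .
\]
For $v\in\CC$ with $|v|\le\frac38$, write $ve^{-i\vartheta}=v_1+iv_2$ and
\[
\mathcal D(v)=\int(1+v_1)g\,dl+\frac{L-L_0}2+\frac14\int\big(v_1(2+\cos b)+2v_2\sin b\big)\,dl .
\]
Let $v_*$ be the point of the disk $\{|v|\le\frac38\}$ nearest to $V$.

\begin{lem}\label{curve}
We always have $\mathcal D(v)\ge-L_0/2$. If $\ell\ge2(\sqrt2-1)L_0$, then $\mathcal D(v)\ge-4L_0|v-v_*|$.
\end{lem}

\begin{proof}
We have $\mathcal D(v)\ge\frac58\int g+\frac18L-\frac12L_0$, which gives the first claim. If $\mathcal D(v)<0$, it also shows that the affine function $\mathcal D$ has slope at most $\int g+L\le4L_0$. So it suffices to prove $\mathcal D(v_*)\ge0$ when $\int g<\infty$.

Let $\av\cdot$ denote the average over the curve. Put $\sigma=2\pi l/L$, with the origin chosen so that $\delta=\vartheta-\sigma$ has mean zero, and set
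\[
m=\av\tau=L_0/L,\quad \beta=\av k,\quad \epsilon^2=\av{\delta_\sigma^2},\quad
U=\av{e^{i\vartheta}(1+2e^{ib})},\quad E=\av{e^{i\vartheta}k}.
\]
Then $\av{\delta^2}\le\epsilon^2$, $|E|\le\beta$ and $V=(U-E)/m$. The hypothesis gives
\begin{equation}\label{apriori}
0\le\beta\le0.172-0.828\,(m-1).
\end{equation}
Since $\frac1{24}(\tau-1)^2+\frac3{32}k^2\ge\frac18(1-\tau)k$ and $\tau^2-\tau+1\ge\frac34$, we have $g\ge\frac5{24}(\tau-1)^2+\frac3{32}k$. Writing a dot for the real scalar product, we obtain
\begin{equation}\label{Dlow}
\frac4L\mathcal D(v_*)\ge2(1-m)+\frac{25}{48}\big((m-1)^2+m^2\epsilon^2\big)+\frac{15}{64}\beta+v_*\cdot(U+E).
\end{equation}
Now $v_*=\lambda(U-E)$ with $0<\lambda\le1/m$, so the last term is $\lambda(|U|^2-|E|^2)$. If $\lambda=1/m$ or $|U|\le|E|$, this is at least $(|U|^2-\beta^2)/m$. Otherwise $|v_*|=\frac38$, and it is at least $\frac38(|U|-|E|)\ge0$. In both cases
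\begin{equation}\label{feedback}
v_*\cdot(U+E)\ge\varrho|U|-\frac{m\varrho^2}4-\frac{\beta^2}m\qquad\text{for all }0\le\varrho\le\tfrac38 .
\end{equation}

\emph{The case $m\le1$.} If $m\le0.9$, then $\beta\le3(1-m)$ by \eqref{apriori}, and $v_*\cdot(U+E)\ge2v_*\cdot E\ge-\frac34\beta$. If $0.9\le m\le1$, then $\beta^2/m\le0.2\beta+2(1-m)$ by \eqref{apriori}, and we use \eqref{feedback} with $\varrho=0$. Either way \eqref{Dlow} is nonnegative.

\emph{The case $m>1$.} Define $A>0$ by $m^2=1+\frac23A+\frac13A^2$. Then $m-1\ge A/3$, and \eqref{apriori} gives $A<\frac9{16}$.

Expand $e^{i(2\vartheta+b)}=\sum c_ne^{in\sigma}$. We have $\sum|c_n|^2=1$ and, as $w$ is closed, $c_0=0$. Put $Q^2=\sum_{n\ne1,2}|c_n|^2$. Hurwitz's formula for the enclosed area gives
\[
m^2=2\sum_{n\ne0}\frac{|c_n|^2}n\le1+|c_1|^2-\frac13Q^2 .
\]
Since the function has modulus one, $\sum c_n\bar c_{n+1}=0$. Cauchy--Schwarz then gives $|c_1||c_2|\le(1-|c_1|^2)^{1/2}Q$. Substituting $|c_2|^2=1-|c_1|^2-Q^2$, we get $Q^2\ge|c_1|^2(1-|c_1|^2)$. Hence $|c_1|^2\ge A$.

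Next, $c_1=\av{e^{i(\vartheta+b+\delta)}}$ and $\av{e^{i(\vartheta-\delta)}}=0$, so
\[
U-2c_1=\av{e^{i\vartheta}(1-e^{-i\delta})(1-2e^{i(b+\delta)})}.
\]
Because $|1-2e^{i(b+\delta)}|^2=1+2|1-e^{i(b+\delta)}|^2\le1+8k+4\delta^2$, it follows that
\[
|U|\ge2\sqrt A-\epsilon\,(1+8\beta+4\epsilon^2)^{1/2}.
\]
Choose $\varrho=\sqrt A/2$. By the AM--GM inequality,
\[
\varrho|U|\ge A-\tfrac49\epsilon^2-\tfrac9{64}A(1+8\beta+4\epsilon^2).
\]
Insert this in \eqref{feedback} and \eqref{Dlow}. The coefficient of $\epsilon^2$ is $(11-31A+25A^2)/144>0$. For the other terms use $2(1-m)=(m-1)^2-\frac23A-\frac13A^2$ and $m-1\ge A/3$. This leaves
\[
\frac4L\mathcal D(v_*)\ge\frac{25}{192}A-\frac5{27}A^2+\beta\Big(\frac{15}{64}-\beta-\frac98A\Big)
\ge0.13A-0.186A^2+\beta(0.234-\beta-1.125A).
\]
The right side is concave in $\beta$, and $0\le\beta\le0.172-0.276A$. At the left endpoint it is positive because $A<\frac9{16}$. At the right endpoint it is at least $0.0106-0.034A+0.048A^2>0$.
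\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $p=1$]
For $a\in\CC$ write $z-a=|z-a|e^{i\vartheta}$, and let
\[
\phi_a=|z-a|\Im(e^{-2i\vartheta}dw),\qquad
W(r,a)=\int_{\{|z-a|<r\}}\Big(1-\tfrac14d\phi_a(\vec Z)-\sqrt2\,\omega_z(\vec Z)\Big)\,d\|Z\| .
\]
By \eqref{stokes}, the projection $z$ pushes $Z$ forward to the plane with multiplicity one. Since $|d\phi_a|\le3$ on unit planes,
\begin{equation}\label{Wlow1}
W(r,a)\ge-\sqrt2\,\pi r^2 .
\end{equation}

\emph{Step 1: slices.} Let $a(r)$ be affine on an interval, with $a'=v$ and $|v|\le\frac38$. The disks $\{|z-a(r)|<r\}$ are nested, so $z=a(r)+re^{i\vartheta}$ defines functions $r,\vartheta$ of $z$. They satisfy
\[
e^{-i\vartheta}dz=(1+v_1)\,dr+i(r\,d\vartheta+v_2\,dr).
\]
Put $\phi=r\Im(e^{-2i\vartheta}dw)$ and $W(r)=W(r,a(r))$. The forms $\phi$ and $\phi_{a(r)}$ agree on the slice at $r$. By Stokes' theorem, the increments of $W$ are therefore integrals of
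\begin{equation}\label{integrand}
1-\tfrac14d\phi-\sqrt2\,\omega_z,\qquad
d\phi=dr\wedge\Im(e^{-2i\vartheta}dw)-2r\,d\vartheta\wedge\Re(e^{-2i\vartheta}dw).
\end{equation}
On a plane where $dr=0$ we have $\omega_z=0$ and $|d\phi|\le2$, so \eqref{integrand} is positive.

Any other Lagrangian plane has an oriented orthogonal basis $(\nu,\mathbf t)$ with $dr(\mathbf t)=0$ and $dr(\nu)=1/(1+v_1)$. The Lagrangian condition forces $dw(\mathbf t)\ne0$. After scaling $\mathbf t$, there are real $t,b,\mu$ with
\[
(dz,dw)(\mathbf t)=\big(ite^{i\vartheta},\,ie^{i(2\vartheta+b)}\big),\qquad
(dz,dw)(\nu)=\big((1+i\mu)e^{i\vartheta},\,t(1-i\mu)e^{i(2\vartheta+b)}\big).
\]
Per unit of $r$ and of $w$-arclength $l$, the density of \eqref{integrand} is
\[
(1+v_1)\Big[(1+t^2)\big(\sqrt{1+\mu^2}-\tfrac12\mu\sin b\big)-\tfrac12t^2\cos b-\sqrt2\,t\Big]-\tfrac14\cos b+\tfrac12v_2\sin b .
\]
It vanishes on the cone, where $a=v=b=\mu=0$ and $t=1/\sqrt2$. In general, with $k=1-\cos b$,
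\[
\sqrt{1+\mu^2}-\tfrac12\mu\sin b\ge\big(1-\tfrac14\sin^2b\big)^{1/2}\ge1-\tfrac14k+\tfrac3{32}k^2 .
\]
With $\tau=\sqrt2\,t$, the density is thus at least
\begin{equation}\label{density}
(1+v_1)g+\tfrac12-\tfrac12(1+v_1)\tau+\tfrac14\big(v_1(2+\cos b)+2v_2\sin b\big).
\end{equation}

For a.e.\ $r$ the slice is a countable sum of closed Lipschitz curves, whose lengths add up to its mass \cite[4.2.25]{Fed}. The total degree of $\vartheta$ on them is one. Their $w$-projections enclose total signed area $\pi r^2$, because $\omega_w=\omega_z$ on $Z$. (To apply Stokes' theorem here, fill each curve by a cone over one of its points.)

On one of these curves $\vartheta$ takes every value. We can therefore translate each of the others in $w$ and splice it into that one. This changes neither the enclosed area nor any integral involving only $\vartheta$, $d\vartheta$ and $dw$. The result is a single curve as in Lemma~\ref{curve}. Since $\int(1+v_1)\tau\,dl=L_0$, \eqref{density} and the coarea formula give
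\begin{equation}\label{increment}
W(r'')-W(r')\ge\int_{r'}^{r''}\mathcal D_r(v)\,dr\qquad(r'<r''),
\end{equation}
where $\mathcal D_r$ belongs to the slice at $r$.

On unit Lagrangian planes $2\omega_z=\omega_z+\omega_w\le1$. Hence $W(r)\ge2\pi r^2-\frac14r\ell-\sqrt2\pi r^2$, and the hypothesis of Lemma~\ref{curve} holds whenever $W(r)\le0$.

\emph{Step 2: moving the center.} Suppose that $\M(T)<\sqrt2\pi$. By \eqref{start} there are $r_0$ and $\varsigma>0$ with $W(r_0,0)<-3\varsigma$. We may assume that the slice at $r_0$ is as in Step~1. Fix $r_*\in(0,r_0)$ with $\sqrt2\pi r_*^2<\varsigma$, and a small $h\in(0,r_*/2)$.

Starting from $a(r_0)=0$, we build radii $r_0>r_1>\cdots$ and a piecewise affine path $a(r)$. Below $r_j$ let $a'$ be the vector $v_*(r_j)$ of the slice at $r_j$. Choose $r_{j+1}\in(r_j-h,r_j-h/2)$ so that its slice is as in Step~1. Stop as soon as $r_j<r_*$.

Let $M_j$ be the mass of $Z$ between the slices at $r_{j+1}$ and $r_j$, so that $\sum M_j\le\|Z\|(\{|z|<r_0\})<\infty$. The vector $V(r)$ is the integral over the slice of a Lipschitz $1$-form, because $e^{ib}dl=-ie^{-2i\vartheta}dw$. Stokes' theorem gives
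\[
|v_*(r)-v_*(r_j)|\le|V(r)-V(r_j)|\le CM_j\qquad\text{for a.e. }r\in(r_{j+1},r_j),
\]
with $C$ independent of $h$.

Suppose that $W(r_j)\le-\varsigma$. If $h$ is small, \eqref{increment} and the first part of Lemma~\ref{curve} show that $W<0$ on $[r_{j+1},r_j]$. The second part then gives $W(r_{j+1})\le W(r_j)+ChM_j$. For small $h$, induction yields $W(r_j)\le-2\varsigma$ for all $j$. At the last radius this contradicts \eqref{Wlow1}.
\end{proof}

\section{An almost calibration}\label{s:cal}

From now on $p$ is large. Constants $C$ and the $O$-notation do not depend on $p$ or on the current, and $o(1)$ refers to $p\to\infty$. We put
\[
\eps=\frac1{2\Lambda},\qquad \eta=p^{-10}.
\]
Write $z=r_1e^{i\theta_1}$ and $w=r_2e^{i\theta_2}$, and set
\[
R=e^s=|u|,\quad h=\frac{r_1^2-r_2^2}{R^2},\quad c=\sqrt{1-h^2},\quad \theta=\theta_2-\theta_1,\quad d\vartheta=\frac{d\theta_1+d\theta_2}2 .
\]
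On the cone, $h$ equals $h_0=1/(p+q)$ and $c$ equals $c_0=h_0/\eps=(1+\eps^2)^{-1/2}$. Let $x=(h-h_0)/c_0$. The forms
\[
e^1=ds,\qquad e^2=c\,d\vartheta,\qquad e^3=\frac{dh}{2c},\qquad e^4=h\,d\vartheta-\tfrac12d\theta
\]
become orthonormal when multiplied by $R$. Writing $e^{ij}=e^i\wedge e^j$, we have $\omega=d(\frac12R^2e^4)=R^2(e^{14}-e^{23})$.

For a unit oriented Lagrangian plane $\xi$ and a $2$-form $\Phi$, put $\av\Phi=R^2\Phi(\xi)$ and $\xi_{ij}=\av{e^{ij}}$. Then $\xi_{14}=\xi_{23}$, and the Pl\"ucker relation shows that
\[
n=(\xi_{12}+\xi_{34},\ \xi_{13}-\xi_{24},\ 2\xi_{14}),\qquad b=(\xi_{12}-\xi_{34},\ \xi_{13}+\xi_{24})
\]
are unit vectors. The cone has $x=0$ and $\xi_{12}=1$. We measure the deviation from it by
\[
\er=x^2+1-\xi_{12},\qquad t=n_3-x .
\]
Note that $|\xi_{ij}|\le\sqrt{2\er}$ for $ij\ne12$, and that $|\xi_{34}|=\frac12|n_1-b_1|\le\er$.

Define functions of $h$ by
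\[
f_0=\frac1{c_0}-1+\frac\eps{c_0}x-2\eps x^2+\eps x^3,\qquad f_1=6\eps^2x^2\log(x^2+\eta^2),\qquad f=f_0+f_1,
\]
and $\mathcal F(h)=\int_{h_0}^h(f-2\eps^3)\,dh$. The form
\[
\alpha=\tfrac12R^2\big[c(1+f)\,e^2+(h+\mathcal F-2\eps s)\,e^4\big]
\]
is smooth on $\CC^2\setminus\{0\}$, since $ce^2$ and $e^4$ are. With primes denoting $d/dh$, put
\[
P=c(1+f),\qquad N=h(1+f)-\tfrac12(c^2f'+\eps).
\]
Differentiation gives
\begin{equation}\label{dalpha}
d\alpha=R^2\big[Pe^{12}+(P-2\eps^3c)e^{34}+(2N+\eps)e^{23}-\eps e^{14}\big]+(h+\mathcal F-2\eps s)\,\omega .
\end{equation}
So on Lagrangian planes the deficit $D=1-d\alpha(\xi)$ is invariant under dilations.

\begin{lem}\label{deficit}
There is an absolute constant $c_*>0$ such that, for large $p$, we have $|D|\le C\er$ and
\[
2D\ge\tfrac{24}{25}n_2^2+c_*\big(t^2+\eps^2x^2+\eps^3\er\big)-6\eps^2x^2\one_{\{|x|\le\eta\}} .
\]
\end{lem}

\begin{proof}
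Let $\mathbf N=(P,0,N)$ and $S=1-P^2-N^2$. By \eqref{dalpha},
\begin{equation}\label{Dsplit}
2D=|n-\mathbf N|^2+S+2\eps^3c\,\big((1-b_1)-(1-n_1)\big).
\end{equation}
Let $S_0,N_0$ be the polynomials obtained from $S,N$ by replacing $f$ with $f_0$. From the definitions,
\[
-\tfrac12S_0'=(1+f_0)\big(h(1+f_0)-\eps-2N_0\big)+N_0N_0' .
\]
At $h_0$ we have $N_0=S_0=0$, $h(1+f_0)=\eps$ and $N_0'=1+2\eps+O(\eps^2)$. Therefore, at $h_0$,
\[
S_0'=0,\qquad -\tfrac12S_0''=(N_0'-1/c_0)^2+\eps^2/c_0^2=5\eps^2+O(\eps^3).
\]
Up to coefficients of size $O(\eps^2)$, we have $f_0=\eps x(1-x)^2$ and
\[
S_0=-2f_0+h(c^2f_0'+\eps)=\eps x^4(4-3x).
\]
Since $x\le1$, these two computations give
\[
S_0\ge\eps x^4-C\eps^2|x|^3-(5+C\eps)\eps^2x^2\ge\tfrac12\eps x^4-(5+C\eps)\eps^2x^2 .
\]
Next, $|f_1|+|xf_1'|\le C\eps^2x^2\log p$, while $N_0=x+O(\eps|x|)$ and $h=x+O(\eps)$. Hence
\begin{align*}
S-S_0&=-2f_1+x(1-x^2)\partial_xf_1+O(\eps^3x^2\log p)\\
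&=\frac{12\eps^2x^4}{x^2+\eta^2}+O\big((\eps^2x^4+\eps^3x^2)\log p\big).
\end{align*}
It follows that $|S|\le Cx^2$ and
\[
S\ge(1-o(1))\eps^2x^2-6\eps^2x^2\one_{\{|x|\le\eta\}}.
\]
Finally, $|P-1|\le C|x|$ and $|N-x|\le C\eps|x|$. Thus
\begin{gather*}
1-n_1\le|n-\mathbf N|^2+Cx^2,\qquad t^2\le2|n-\mathbf N|^2+C\eps^2x^2,\\
\er\le C\big(|n-\mathbf N|^2+x^2+c(1-b_1)\big).
\end{gather*}
Both claims now follow from \eqref{Dsplit}.
\end{proof}

\section{Reduction to an estimate on one annulus}\label{s:red}

Let $C_0=\sqrt{6/c_*}$, and fix $\delta>0$ with $(5+C_0)\delta\le\frac18$. Fix $L\ge1$ and a smooth even function $\kappa(s)$, nonincreasing in $|s|$ and positive exactly on $(-L,L)$. Fix also $0\le\rho\in C_c^\infty(-L,L)$. We require
\begin{equation}\label{weights}
\int\kappa=\int\rho=1,\qquad \int\frac{\rho^2}\kappa\le(1+\delta)^2,\qquad \int\frac{(\rho')^2}\kappa\le\delta^2 .
\end{equation}
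To achieve this, take for $\rho$ a normalized cutoff of $\kappa$, and then stretch both functions. From now on constants may depend on these choices, which do not involve $p$.

Let $\chi(s)=\int_s^\infty\kappa$ and $\tau=\Lambda\theta$. Let $0\le\zeta(x)\le1$ be smooth, equal to $1$ for $|x|\le\frac14$ and to $0$ for $|x|\ge\frac12$. For a Lagrangian cycle $Z$ of locally finite mass, define
\[
W(r,a)=\int\chi(s-\log r)\,D\,d\|Z\|,\qquad
\mathsf d(r,a)=\frac1{2\pi\Lambda}Z\big(\rho(s-\log r)\,\zeta\,ds\wedge d\tau\big),
\]
where the coordinates of Section~\ref{s:cal} are now centered at $a\in\CC^2$. The cutoff argument for \eqref{stokes} gives
\begin{equation}\label{Wsmooth}
W(r,a)=\int\chi(s-\log r)\,d\|Z\|-Z\big(\kappa(s-\log r)\,ds\wedge\alpha\big).
\end{equation}
So $W$ and $\mathsf d$ are smooth, and $r\partial_rW=\int\kappa(s-\log r)D\,d\|Z\|$. The function $\mathsf d$ is an averaged degree, and equals one for a cone with vertex $a$.

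\begin{thm}\label{annulus}
Let $p$ be large. Suppose that at some $(r,a)$ we have
\[
\tfrac12\le\mathsf d\le\tfrac32,\qquad \nabla_aW=0,\qquad \partial_rW\le0 .
\]
Then, in the annulus $\{e^{-L}r<|u-a|<e^Lr\}$, $Z$ equals the image of $\Co$ under a map $(z,w)\mapsto a+e^{i\Theta_0}(z,w)$. In particular $\partial_rW=0$ at $(r,a)$.
\end{thm}

The proof is given in Section~\ref{s:ann}. Here we prove a lemma on $\mathsf d$ and deduce Theorem~\ref{main}. By translation and dilation, estimates at a given $(r,a)$ reduce to the case $(r,a)=(1,0)$, in which we state them.

Let $\Theta=q\theta_1-p\theta_2$ and $dy=h_0\,d\Theta$. Then
\[
dx=\frac{2c}{c_0}e^3,\qquad d\tau=\frac1\eps\Big(\frac hce^2-e^4\Big),\qquad dy=e^4-\frac{c_0x}ce^2 .
\]
On $\{|x|\le\frac12\}$ this gives
\begin{equation}\label{table}
\begin{gathered}
J:=\av{ds\wedge d\tau}=1+O(p\sqrt\er),\qquad \av{dx\wedge d\tau}=-n_3+O(p\er),\qquad \av{ds\wedge dx}=2\xi_{13}+O(\er),\\
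\av{ds\wedge dy}=\tfrac12n_3-x+O(\er),\qquad \av{dy\wedge d\tau}=-\xi_{24}+O(\er).
\end{gathered}
\end{equation}

Put $\mm=R^{-2}\|Z\|$, so that $Z(\Phi)=\int\av\Phi\,d\mm$. We project by $(s,\tau)$ to the cylinder $\R\times(\R/2\pi\Lambda\Z)$. For a function $F$ supported in $\{|x|\le\frac12\}$, let $F^*(s,\tau)$ be the sum of $F\operatorname{sgn}J$ over the fiber. Points are always counted with multiplicity. By the area formula,
\[
\int\psi F^*\,ds\,d\tau=\int\psi FJ\,d\mm\qquad\text{for }\psi=\psi(s,\tau).
\]
If $F$ is smooth, then $\partial Z=0$ implies that $F^*\in BV_{\rm loc}$. Its total variation measure is at most the projection of $(|\av{dF\wedge d\tau}|+|\av{ds\wedge dF}|)\,\mm$.

Let $\mathsf w(s)$ be either $\kappa$ or $e^{2s}\chi$, and put $\E_{\mathsf w}=\int\mathsf w\,\er\,d\mm$. Both weights are bounded below on the support of $\rho$. They satisfy $\int_s^\infty\mathsf w\le C\mathsf w(s)$ for $s\ge0$, and $\int_{-\infty}^s\mathsf w\le C\mathsf w(s)$ for $s\le0$. Integrating first along the $s$-lines and then around the circle, we get the Poincar\'e inequality
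\begin{equation}\label{poincare}
\int\mathsf w\,|G-\bar G|\,ds\,d\tau\le Cp\int\mathsf w\,|\nabla G|,\qquad
\bar G=\frac1{2\pi\Lambda}\int\rho\,G\,ds\,d\tau,
\end{equation}
for $G\in BV_{\rm loc}$.

\begin{lem}\label{degree}
Suppose that $\frac12\le\mathsf d\le\frac32$.
\begin{enumerate}
\item[(i)] We have $|\mathsf d-1|\le Cp\,\E_{\mathsf w}$ and $\int\mathsf w|\zeta^*-1|\,ds\,d\tau\le Cp^2\E_{\mathsf w}$.
\item[(ii)] If $0\le\psi(s,\tau)\le K\mathsf w$, then $\int\psi\,d\mm\le(1+\frac1p)\int\psi\,ds\,d\tau+CKp^4\E_{\mathsf w}$.
\item[(iii)] If also $W\le\eta^2$, then $|\mathsf d-1|\le\frac14$ and $p/C\le\int\chi\,d\|Z\|\le Cp$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\er\ge\frac1{16}$ wherever $\zeta\ne1$. So \eqref{table} and \eqref{poincare} give $\int\mathsf w|\zeta^*-\mathsf d|\le Cp^2\E_{\mathsf w}$. The function $\zeta^*$ is an integer unless the fiber meets $\{0<\zeta<1\}$, and the set of such fibers has $\mathsf w$-measure at most $Cp\,\E_{\mathsf w}$. Hence $|\mathsf d-1|=\operatorname{dist}(\mathsf d,\Z)\le Cp\,\E_{\mathsf w}$, and (i) follows.

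For (ii), note that \eqref{table} implies $1\le(1+\frac1p)\zeta J+Cp^4\er$. Multiply by $\psi$, integrate, and use (i).

For (iii) take $\mathsf w=e^{2s}\chi$. By (ii), $\int\chi\,d\|Z\|\le Cp+Cp^4\E_{\mathsf w}$. Lemma~\ref{deficit} then gives
\[
c_*\eps^3\E_{\mathsf w}\le2\eta^2+C\eps^2\eta^2(p+p^4\E_{\mathsf w}),
\]
so $\E_{\mathsf w}\le Cp^3\eta^2$. This proves the bound on $\mathsf d$ and the upper mass bound. The lower one follows from $\pi\Lambda\le\int\rho\zeta J\,d\mm\le C\int\chi(1+p^2\er)\,d\|Z\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for large $p$, assuming Theorem~\ref{annulus}]
Suppose that $\M(T)\le\pi\Lambda$. We must show that $Z=\Co$. Consider the closed set
\[
\mathcal U=\big\{(r,a):\ W(r,a)\le\eta^2r^2,\ \ \tfrac12\le\mathsf d(r,a)\le\tfrac32\big\}.
\]
By Lemma~\ref{degree}(iii), its points with $W<\eta^2r^2$ are interior points, and $W\ge-Cpr^2$ on $\mathcal U$.

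The set $\mathcal U\cap\{r_1\le r\le r_0\}$ is compact whenever $0<r_1<r_0$. Indeed, as $|a|\to\infty$ the ball $B_{e^Lr}(a)$ meets at most one nearly flat sheet of $\Co$, and its $\|Z-\Co\|$-measure tends to zero. For large $p$ this violates the lower mass bound in Lemma~\ref{degree}(iii).

Let $m(r)$ be the minimum of $W(r,\cdot)$ over $\{a:(r,a)\in\mathcal U\}$, or $+\infty$ if this set is empty. We claim that
\begin{equation}\label{mono}
r_1<r_0\quad\text{and}\quad m(r_0)<\eta^2r_1^2\qquad\Longrightarrow\qquad m(r_1)\le m(r_0).
\end{equation}
For small $\sigma>0$, minimize $W+\sigma r$ over $\mathcal U\cap\{r_1\le r\le r_0\}$. At a minimum point $W\le m(r_0)+\sigma r_0<\eta^2r^2$. So the point is interior to $\mathcal U$, and $\nabla_aW=0$ there. If $r>r_1$ we would also have $\partial_rW\le-\sigma$, contradicting Theorem~\ref{annulus}. Thus $r=r_1$, and \eqref{mono} follows as $\sigma\to0$.

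As $r\to\infty$ we have $\mathsf d(r,0)\to1$, and $\limsup W(r,0)\le\M(T)-\pi\Lambda$ by \eqref{start}. Hence \eqref{mono} shows that $m(r)\le\M(T)-\pi\Lambda\le0$ for all $r$, and then that $m$ is nondecreasing. Since $m(r)\ge-Cpr^2$, we conclude that $m\equiv0$ and $\M(T)=\pi\Lambda$.

Now for each $r$ there is $a_r$ such that $(r,a_r)$ is an interior minimum point of $W$ on $\mathcal U$. By Theorem~\ref{annulus}, $Z$ equals a rotated cone with vertex $a_r$ in the corresponding annulus. If this cone shares a set of positive area with $\Co$, then by analyticity it is $\Co$ and $a_r=0$. This happens for all large $r$, because $Z-\Co$ has finite mass. So $Z-\Co$ is supported in a smallest ball $\overline B_{r_*}$.

If $r_*>0$, take $r=r_*$. The piece of cone in the annulus has diameter greater than $2r_*$, so part of it lies outside $\overline B_{r_*}$. Again it is $\Co$ and $a_r=0$, which contradicts the choice of $r_*$. Hence $Z=\Co$.
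\end{proof}

\section{Proof of the estimate on one annulus}\label{s:ann}

We assume the hypotheses of Theorem~\ref{annulus} at $(r,a)=(1,0)$. Write
\[
\E=\E_\kappa,\qquad \|F\|^2=\int\kappa F^2\,d\|Z\|,\qquad X=\|x\one_{\{|x|\le\eta\}}\| .
\]
On the support of $\kappa$ the measures $\mm$ and $\|Z\|$ are comparable. Since $\int\kappa D\,d\|Z\|\le0$, Lemma~\ref{deficit} gives
\begin{equation}\label{small}
\|n_2\|\le\tfrac52\eps X,\qquad \|t\|\le C_0\eps X,\qquad \|x\|\le C_0X,\qquad \E\le CpX^2 .
\end{equation}
By Lemma~\ref{degree}(ii), $X^2\le C\eta^2(p+p^4\E)$. Therefore
\begin{equation}\label{small2}
X\le C\sqrt p\,\eta,\qquad \int\kappa\,d\mm\le Cp,\qquad \int\kappa\sqrt\er\,d\mm\le CpX .
\end{equation}
Our goal is to show that $X=0$. The first lemma is where multiplicity one is used.

\begin{lem}\label{single}
Let $x^*=(\zeta x)^*$, and let $\hat x$ be its truncation to $[-\eta,\eta]$. Then
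\[
X^2\le\int\kappa R^2\hat x^2\,ds\,d\tau+o(1)X^2 .
\]
Moreover, there is $\Theta_0\in\R$ such that $\int\kappa|e^{i\Theta}-e^{i\Theta_0}|^2\,d\mm\le Cp^3X$.
\end{lem}

\begin{proof}
Let $B=|\zeta^*-1|+2\sum_{J<0}\zeta$, where the sum runs over the fiber. By \eqref{table}, $|J|\le Cp^2\er$ wherever $J<0$. With Lemma~\ref{degree}(i), this gives $\int\kappa B\,ds\,d\tau\le Cp^2\E$.

The sum of $\zeta$ over a fiber is at most $1+B$. So if a fiber contains a point $u_0$ with $\zeta(u_0)=1$, its other points have total $\zeta$-weight at most $B$. If in addition $|x(u_0)|\le\eta$, it follows that $|x(u_0)|\le|\hat x|+B$. Thus on almost every fiber
\[
\sum x^2\one_{\{|x|\le\eta\}}\le\hat x^2+3\eta B .
\]
Integrating, and using $1\le|J|+Cp\sqrt\er$ and $x^2\sqrt\er\le\eta\er$ on $\{|x|\le\eta\}$, we obtain the first claim with error $Cp^2\eta\E=o(1)X^2$.

Now let $G=(\zeta e^{i\Theta})^*$. By \eqref{table}, \eqref{poincare} and \eqref{small2},
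\[
\int\kappa|G-\bar G|\,ds\,d\tau\le Cp^2\int\kappa\sqrt\er\,d\mm\le Cp^3X .
\]
At a point $u_0$ with $\zeta(u_0)=1$ we have $|e^{i\Theta(u_0)}-G|\le2B$; note that $B\ge2$ if $J(u_0)<0$. So on almost every fiber
\[
\sum_{\zeta=1}\min(|e^{i\Theta}-\bar G|,1)\le|G-\bar G|+3B .
\]
Since $1\le2|J|\one_{\{\zeta=1\}}+Cp^2\er$, we get $\int\kappa\min(|e^{i\Theta}-\bar G|,1)\,d\mm\le Cp^3X$. Take for $e^{i\Theta_0}$ a point of the unit circle nearest to $\bar G$.
\end{proof}

The condition $\nabla_aW=0$ controls the two frequencies generated by translations.

\begin{lem}\label{center}
For $\ell=p$ and $\ell=q$ we have $\big|\int\kappa R\,x\,e^{i\ell\theta}\,d\mm\big|\le CX\log p$.
\end{lem}

\begin{proof}
Differentiate \eqref{Wsmooth} in the direction of a constant vector $\mathbf v$. By Cartan's formula,
\begin{equation}\label{gradient}
0=\int\kappa\,ds(\mathbf v)\,D\,d\|Z\|+Z(\kappa\,ds\wedge\iota_{\mathbf v}d\alpha),
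\end{equation}
and the first term is $O(\E)$. If $\Omega$ is a constant $2$-form, then $k(s)\kappa\,ds\wedge\iota_{\mathbf v}\Omega$ is the differential of a compactly supported form for every smooth $k$. We may therefore replace $d\alpha$ in \eqref{gradient} by
\[
\Phi=d\alpha-(\omega_z+\omega_w)+\eps(2s+1)\,\omega .
\]
Since $\omega_z+\omega_w=R^2[c(e^{12}+e^{34})+2he^{23}]+h\omega$, formula \eqref{dalpha} gives
\[
\Phi=R^2\big[cf\,e^{12}+c(f-2\eps^3)e^{34}+(2hf-c^2f'-\eps-\mathcal F)e^{23}+\mathcal Fe^{14}\big].
\]
The four coefficients are $\eps x$, $\eps x$, $\eps(4x-2)$ and $0$, each up to a constant of size $O(\eps^2)$ and an error $O(\eps^2|x|\log p+\eps x^2)$.

Let $j\in\{1,2\}$, with upper signs for $j=1$ and lower signs for $j=2$. Take for $\mathbf v$ the constant complex vector in the $j$-th coordinate plane with $dr_j(\mathbf v)=e^{i\theta_j}$ and $r_jd\theta_j(\mathbf v)=ie^{i\theta_j}$. Its components are
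\[
\big(Re^k(\mathbf v)\big)_{k=1}^4=\frac{e^{i\theta_j}}{\sqrt2}\left(\sqrt{1\pm h},\ i\sqrt{1\mp h},\ \pm\sqrt{1\mp h},\ \pm i\sqrt{1\pm h}\right).
\]
We also have $d\theta_j=\frac{1\mp h}ce^2\pm e^4$. Up to errors $O(\er+\eps\sqrt\er\log p)$, we obtain
\begin{align*}
\frac{\sqrt2}{\eps R}\,e^{-i\theta_j}\av{ds\wedge\iota_{\mathbf v}\Phi}&=\gamma_0\mp4x-2i\xi_{13},\\
-ie^{-i\theta_j}\av{ds\wedge d(\zeta e^{i\theta_j})}&=\gamma_1\pm\tfrac12(t-x),\\
-ie^{-i\theta_j}\av{ds\wedge d(\zeta xe^{i\theta_j})}&=x-2i\xi_{13},
\end{align*}
where $\gamma_0=\pm2+O(\eps)$ and $\gamma_1=1+O(\eps)$ are constants.

Integrate each line against $\kappa Re^{i\theta_j}\,d\mm$. The first left side gives $O(p\E)$ by \eqref{gradient}. The other two give zero, because $\partial Z=0$. Subtracting from the first line the third line and $\gamma_0/\gamma_1$ times the second, we find
\[
\Big|\int\kappa Re^{i\theta_j}(4x\pm t)\,d\mm\Big|\le Cp\,\E+C\eps\log p\int\kappa\sqrt\er\,d\mm\le CX\log p .
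\]
The term with $t$ is at most $C\sqrt p\,\|t\|\le CX$. Finally, $\theta_1=p\theta+\Theta$ and $\theta_2=q\theta+\Theta$. By Lemma~\ref{single}, replacing $\Theta$ with $\Theta_0$ costs at most $C\|x\|(p^3X)^{1/2}\le CX$.
\end{proof}

The remaining frequencies are controlled by a spectral gap. For a function on the cylinder write $[U]^2=\int\kappa U^2\,ds\,d\tau$.

\begin{lem}\label{dual}
If $U(s,\tau)$ is measurable and $|U|\le e^L\eta$, then, for large $p$,
\[
\int\kappa R\,U\,x^*\,ds\,d\tau\le\tfrac67[U]X+o(1)X^2 .
\]
\end{lem}

\begin{proof}
By approximation we may take $U$ smooth. We write $\approx$ for equality up to $O(p^3\eta\E)$, which is $o(1)X^2$. Since $|\zeta xJ-x|\le Cp\er$, the left side is $\approx\int\kappa RUx\,d\mm$.

We will use the following consequence of Cauchy--Schwarz and Lemma~\ref{degree}(ii). If $|\Psi(s,\tau)|\le Cp^2\eta\kappa$ and $\|F\|\le CX$, then
\begin{equation}\label{CS}
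\Big|\int R\,\Psi F\,d\mm\Big|\le\Big(1+\frac1p\Big)\|F\|\Big(\int\frac{\Psi^2}\kappa\,ds\,d\tau\Big)^{1/2}+o(1)X^2 .
\end{equation}

Split $\int\kappa U\,ds=U_0(\tau)+U_1(\tau)$, where $U_0$ consists of the Fourier modes $e^{i\ell\theta}$ with $|\ell|\in\{p,q\}$. Both terms are $O(\eta)$ and have $L^2(d\tau)$-norm at most $[U]$. Write
\[
\kappa U=\kappa U_0+\rho U_1+\partial_s\Psi,
\]
with $\Psi$ supported in $\{|s|\le L\}$. The monotonicity of $\kappa$ gives $|\Psi|+|\partial_s\Psi|\le C\eta\kappa$ and $\int\Psi^2/\kappa\le C[U]^2$. We treat the three terms in turn.

\emph{The term $\kappa U_0$.} The four Fourier coefficients of $U_0$ are at most $Cp^{-1/2}[U]$. By Lemma~\ref{center}, this term contributes $o(1)[U]X$.

\emph{The term $\partial_s\Psi$.} The identity $Z(d(R\Psi\zeta x\,d\tau))=0$ and \eqref{table} give
\[
\int R\,\partial_s\Psi\,x\,d\mm\approx\int R\,\Psi\,t\,d\mm .
\]
By \eqref{CS} and \eqref{small}, this is at most $C\eps[U]X+o(1)X^2$.

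\emph{The term $\rho U_1$.} The mode $e^{i\ell\theta}$ has frequency $\nu=\ell/\Lambda$ in $\tau$. We have $pq-(p-1)^2=3p-1$ and $(q+1)^2-pq=3p+4$. Hence
\[
|1-\nu^2|\ge\frac{3-o(1)}p\max(1,|\nu|)\qquad\text{for all integers }\ell\text{ with }|\ell|\notin\{p,q\}.
\]
So $\psi''+\psi=U_1$ has a periodic solution $\psi(\tau)$ with
\[
\|\psi\|_{L^2},\ \|\psi'\|_{L^2}\le(1+o(1))\frac p3[U].
\]
The equation and the Sobolev inequality on the circle also give $\|\psi\|_{C^2}\le Cp^2\eta$. Now evaluate $Z$ on the differential of
\[
R\,\rho\,\zeta\,\big(2\psi\,dy+x\psi'\,ds+x\psi\,d\tau\big).
\]
By \eqref{table}, up to errors $O(p^3\eta\kappa\er)$, the three summands contribute $R$ times
\[
(\rho+\rho')\psi(n_3-2x)+2\rho\psi'\xi_{24},\qquad
-\rho\psi''x-2\rho\psi'\xi_{13},\qquad
(\rho+\rho')\psi x-\rho\psi n_3 .
\]
Their sum is $-\rho(\psi''+\psi)x+\rho'\psi t-2\rho\psi'n_2$. Therefore
\[
\int R\,\rho\,U_1x\,d\mm\approx\int R\,\big(\rho'\psi\,t-2\rho\psi'n_2\big)\,d\mm .
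\]
By \eqref{CS}, \eqref{weights} and \eqref{small}, the right side is at most
\[
(1+o(1))\frac{p\eps}3\big(C_0\delta+5(1+\delta)\big)[U]X+o(1)X^2 .
\]
Since $p\eps<\frac12$ and $\frac16(5+\frac18)<\frac67$, adding the three terms proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{annulus}]
Apply Lemma~\ref{dual} to $U=R\hat x$ on $\{|s|\le L\}$. Since $\hat x^2\le\hat x\,x^*$, it gives
\[
[U]^2\le\tfrac67[U]X+o(1)X^2,
\]
and so $[U]\le(\frac67+o(1))X$. On the other hand, Lemma~\ref{single} gives $(1-o(1))X\le[U]$. For large $p$ this forces $X=0$.

By \eqref{small} and Lemma~\ref{single}, we now have $x=0$ and $e^{i\Theta}=e^{i\Theta_0}$ at $\|Z\|$-almost every point of the annulus. These equations define the rotated cone $e^{i\Theta_0}\Co$. By the constancy theorem \cite[4.1.31]{Fed}, $Z$ is an integer multiple of it in the annulus. The multiple equals $\mathsf d$, so it is one.
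\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} H.~Brezis and P.~Mironescu, \emph{Sobolev maps to the circle}, Birkh\"auser, 2021.
\bibitem{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{GLO} F.~Gaia, X.~Li and G.~Orriols, \emph{All stable Schoen--Wolfson cones are minimizing}, arXiv:2611.27966.
\bibitem{GOR} F.~Gaia, G.~Orriols and T.~Rivi\`ere, \emph{A variational construction of Hamiltonian stationary surfaces with isolated Schoen--Wolfson conical singularities}, arXiv:2311.15734.
\bibitem{Law} G.~Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. \textbf{91} (1991), no.~446.
\bibitem{Min} W.~P.~Minicozzi II, \emph{The Willmore functional on Lagrangian tori: its relation to area and existence of smooth minimizers}, J. Amer. Math. Soc. \textbf{8} (1995), 761--791.
\bibitem{Orr} G.~Orriols, \emph{Existence and partial regularity of Legendrian area-minimizing currents}, arXiv:2406.09378.
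\bibitem{Qiu} W.~Qiu, \emph{Non-orientable Lagrangian surfaces with controlled area}, Math. Res. Lett. \textbf{8} (2001).
\bibitem{SS} R.~Schoen and L.~Simon, \emph{A new proof of the regularity theorem for rectifiable currents which minimize parametric elliptic functionals}, Indiana Univ. Math. J. \textbf{31} (1982), 415--434.
\bibitem{SW} R.~Schoen and J.~Wolfson, \emph{Minimizing area among Lagrangian surfaces: the mapping problem}, J. Differential Geom. \textbf{58} (2001), 1--86.
\bibitem{Weiss} G.~S.~Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. \textbf{138} (1999), 23--50.
\end{thebibliography}

\end{document}
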